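\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\dl}{\langle\!\langle}
\newcommand{\dr}{\rangle\!\rangle}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Open invariants of formal toric Calabi-Yau 3-orbifolds]{Open Gromov-Witten Invariants of Formal Toric Calabi-Yau 3-Orbifolds}
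\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove open mirror symmetry in all genera for toric Calabi-Yau 3-orbifolds, with no semi-projectivity assumption. The theorem holds more generally for the formal 3-orbifolds obtained by gluing lattice triangles along parallel sides. Each compact invariant curve has its own K\"ahler parameter, there may be any number of inner and outer branes, and the framing is arbitrary. The mirror curve is glued from the mirror curves of the affine charts and need not lie in $(\bC^*)^2$. Special cases are (i) the disk mirror theorem of Fang-Liu, (ii) the remodeling conjecture for semi-projective targets, and (iii) a remodeling theorem for the banana configuration, whose mirror is a theta divisor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Open Gromov-Witten invariants}
Let $X$ be a smooth toric Calabi-Yau 3-fold with a framed Aganagic-Vafa brane $L$. The open Gromov-Witten (GW) invariants of $(X,L)$ are virtual counts of bordered holomorphic curves with boundary on $L$. They are defined by torus localization, which sees only the formal neighborhood of the invariant curves. This has two consequences \cite{LLLZ}, \cite[Section 3]{FL}.
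\begin{itemize}
\item The invariants are sums of finer ones, in which the degree on each compact invariant curve is fixed separately. If $X$ is semi-projective and its mirror curve has genus $\fg$ and $\fn$ punctures, there are $3\fg-3+\fn$ such curves, while $H_2(X)$ has rank $\fg-3+\fn$.
\item The finer invariants exist for every formal toric Calabi-Yau (FTCY) graph. The graph may come from a non-regular triangulation, be periodic, or be non-planar.
\end{itemize}
We construct a mirror for these invariants and their orbifold versions.

\subsection{The topological vertex: conjectures and results}
The topological vertex \cite{AKMV, LLLZ} computes the invariants of an FTCY graph in a fixed degree and all genera. Its gluing rule was derived by localization in \cite{DF}, and in \cite{Ro} for orbifolds. In \cite{AKMV, ADKMV} this rule is interpreted as the sewing of pairs of pants in the B-model. The role of the pants decomposition in topological recursion is discussed in \cite{BS}.

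\subsection{Mirror symmetry: conjectures and results}
Aganagic-Vafa and Aganagic-Klemm-Vafa \cite{AV, AKV} predicted that the disk potential is an Abel-Jacobi integral on the Hori-Vafa curve in $(\bC^*)^2$. Fang and Liu \cite{FL} proved this for smooth semi-projective $X$, for inner and outer branes and every integer framing. Fang-Liu-Tseng \cite{FLT} extended it to orbifolds.

The remodeling conjecture \cite{BKMP} states that topological recursion \cite{EO} on the same curve gives the potentials of all genera. It was proved by Eynard-Orantin \cite{EO2} in the smooth case and by Fang-Liu-Zong \cite{FLZ1, FLZ2} for orbifolds. Fang-Liu-Yu-Zong have treated descendants \cite{FLYZ1} and, most recently, arbitrary collections of inner and outer branes with fractional framing \cite{FLYZ2}.

These theorems assume that the target is semi-projective, and they record degrees only in $H_2$. Beyond that class, Guo-Xu-Zhang \cite{GXZ} treat the local curves $\cO_{\bP^1}(p-1)\oplus\cO_{\bP^1}(-p-1)$. In general the Hori-Vafa curve cannot serve as the mirror. For a non-regular triangulation it has no large radius limit, and for a periodic graph it is not defined. In the periodic case theta divisors were proposed in \cite{HIV} and obtained by SYZ methods in \cite{KL}.

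\subsection{Summary of results}
Let $\Gamma$ be any finite collection of lattice triangles glued along parallel sides.
\begin{enumerate}
\item[(i)] We construct a family of mirror curves for $\Gamma$, with one flat coordinate for each compact edge and each twisted sector of age one ({\bf Proposition \ref{pro:curve}}). In the smooth case it is the universal curve near a maximally degenerate point of $\Mbar_{\fg,\fn}$.
\item[(ii)] We prove that the Abel-Jacobi integral, the Bergman kernel and the topological recursion of this curve give the open GW potentials of $\Gamma$ in all genera, for all inner and outer branes, at every framing. The free energies give the closed potentials of genus at least two ({\bf Theorem \ref{thm:main}}).
\item[(iii)] For a semi-projective target we recover the Hori-Vafa curve, and in the smooth case the mirror map and disk formula of \cite{FL}. We also discuss a non-projective example and the banana configuration (Section \ref{sec:formula}).
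\end{enumerate}
Two limitations should be stated. As in \cite{FLYZ2}, all branes are framed by one subtorus; for smooth targets and outer branes, independent framings then follow from \cite[Proposition 3.1]{FL}. For the closed potentials of genus $0$ and $1$ we obtain only the derivatives in the K\"ahler parameters.

The proof uses no $I$-function. We show that both sides obey the same first-order equation in each edge parameter, and that they agree when all edge parameters vanish. The plan of comparing at large radius and then differentiating is that of \cite{EO2}, where the derivatives are given by special geometry. Our deformations change the periods of $dx$, and we derive the required formula from the loop equations. The computation for one triangle adapts \cite{FLZ1}. The use of symplectic areas as coordinates on a space of curves follows \cite{KS}. A factorization of topological recursion at a different kind of node, the conifold degeneration, is proved in \cite{CCFZ}.

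\subsection{Outline of the paper}
Section \ref{sec:geometry} describes the targets and Section \ref{sec:GW} their GW invariants. Section \ref{sec:mirror} defines the mirror curve and states the theorem, which is proved in Section \ref{sec:proof}. Section \ref{sec:formula} contains special cases.

\section{Geometry and Topology of Formal Toric Calabi-Yau 3-Orbifolds}\label{sec:geometry}

\subsection{Triangle complexes}
Let $N\cong\bZ^2$ be an oriented lattice with dual $M$. A \emph{flag} $h$ is a side of a lattice triangle in $N_\bR$. It has a lattice length $m_h$ and a primitive inward normal $u_h\in M$.

\begin{definition}
A \emph{triangle complex} $\Gamma$ is a finite collection of lattice triangles $\triangle_v$, together with a set of disjoint pairs $e=\{h,\bar h\}$ of flags such that $m_{\bar h}=m_h$ and $u_{\bar h}=-u_h$. The pairs are \emph{edges}, and unpaired flags are \emph{legs}. We assume that the dual graph is connected.
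\end{definition}

Paired sides are identified by translation. The fan of a toric Calabi-Yau 3-orbifold is the cone over such a complex lying in the plane. When all triangles are unimodular, the dual graph is an FTCY graph of \cite{LLLZ} with trivalent vertices and possibly noncompact edges.

We label the vertices of $\triangle_v$ counterclockwise by $b_1,b_2,b_3$. When a flag $h$ is under discussion, we take $h=[b_2,b_3]$ and use primes for the data of $\bar h$. Thus $b_2'-b_3'=b_3-b_2$.

\subsection{Charts and twisted sectors}
The chart of $\triangle_v$ is $\cX_v=[\bC^3/G_v]$, where
\[
G_v=\Big\{c\in[0,1)^3 : |c|:=c_1+c_2+c_3\in\bZ,\ \sum c_ib_i\in N\Big\}
\]
acts with eigenvalues $e^{2\pi ic_j}$. The integer $|c|\in\{0,1,2\}$ is the \emph{age}. We identify the elements of age one with the lattice points $b=\sum c_ib_i$ of $\triangle_v$ other than its vertices. Each such point has a parameter $\tau_b$, and points identified along an edge share their parameter. Each edge $e$ corresponds to a compact invariant curve $C_e$ and has a parameter $Q_e$.

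\subsection{Framing}
A \emph{framing} is a nonzero vector $\xi\in N_\bC$, viewed in the Lie algebra of the Calabi-Yau torus. Its weights $a_i$ on $\cX_v$ are given by $\xi=\sum a_ib_i$ and $\sum a_i=0$. Put
\[
\alpha_h=\langle u_h,\xi\rangle=a_1|G_v|/m_h .
\]
The framing is \emph{generic} if $\alpha_h\ne0$ for all flags. For a unimodular triangle, $\xi=(b_1-b_3)+f(b_2-b_3)$ has weights $(1,f,-1-f)$. This is the framing $f$ of \cite{FL} for a brane on $h$.

\subsection{Disk classes}
Let $K_h$ be a set of representatives for
\[
\{k\in N: d:=\langle u_h,k\rangle>0\}\big/\bZ(b_2-b_3).
\]
Its elements label the invariant orbifold disks along the axis of $\cX_v$ dual to $h$. There are $m_h$ of them for each winding number $d$. An outer brane on $h$ bounds the disks in $K_h$, and an inner brane bounds those in $K_h\sqcup K_{\bar h}$.

Write $k=\sum\nu_ib_i$ with $\sum\nu_i=0$. Set $n_i=\lfloor\nu_i\rfloor$ and $c=c(k)=(\nu_i-n_i)_i\in G_v$. If $\alpha_h\neq0$, define $z=z_k$ and $\phi=\phi_k$ by $\xi=z\,(k+\phi\,(b_2-b_3))$. Then
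\begin{equation}\label{eqn:weights}
z=\frac{\alpha_h}{d},\qquad (a_1,a_2,a_3)=z\,(\nu_1,\nu_2+\phi,\nu_3-\phi),\qquad n_1+n_2+n_3=-|c|.
\end{equation}
On an edge we choose $K_{\bar h}=-K_h$ and write $\bar k=-k$. The class $\bar k$ has the same $d$ and $\phi$ as $k$, and $z_{\bar k}=-z_k$.

\section{Gromov-Witten Invariants}\label{sec:GW}

\subsection{Descendant invariants of a chart}
The equivariant Chen-Ruan cohomology $H_v$ of $\cX_v$ has a basis $\one_c$, $c\in G_v$, with unit $\one=\one_0$ and
\[
\one_c\one_{c'}=\prod_ia_i^{\lfloor c_i+c_i'\rfloor}\,\one_{c+c'},\qquad
(\one_c,\one)=\frac{\delta_{c,0}}{|G_v|a_1a_2a_3}.
\]
Let $\one^c$ be the dual basis. Write $\langle\cdots\rangle_g$ for the descendant invariants of $\cX_v$, with the usual unstable terms
\begin{gather*}
\Big\langle\frac{\gamma}{z-\psi}\Big\rangle_0=z(\gamma,\one),\qquad
\Big\langle\frac{\gamma}{z-\psi},\gamma'\Big\rangle_0=(\gamma,\gamma'),\\
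\Big\langle\frac{\gamma}{z-\psi},\frac{\gamma'}{z'-\psi}\Big\rangle_0=\frac{(\gamma,\gamma')}{z+z'}.
\end{gather*}
Let $\dl\cdots\dr_g^v=\sum_l\langle\cdots,\tau_v,\dots,\tau_v\rangle_g/l!$, with $l$ insertions of $\tau_v=\sum_{b\in\triangle_v}\tau_b\one_b$.

\subsection{Open invariants of $\Gamma$}
For a toric orbifold $\cX$, virtual localization \cite[Section 9]{Liu} expresses descendant invariants as sums over connected graphs, weighted by $1/|\mathrm{Aut}|$, with the following rules.
\begin{itemize}
\item A vertex is labeled by a triangle $v$ and a genus, and contributes a correlator $\dl\cdots\dr^v$. The total genus is the sum of the vertex genera and the first Betti number of the graph.
\item An edge is labeled by a pair $\{k,\bar k\}$. This pair determines an invariant cover $\varphi$ of some $C_e$, of degree $d$, with $m_hd$ automorphisms. The edge contributes $Q_e^d\,\mathsf e_k/(m_hd)$, where $\mathsf e_k$ is the inverse Euler class of the moving part of $H^0(\varphi^*T\cX)-H^1(\varphi^*T\cX)$. It inserts $\one^{c(k)}/(z_k-\psi)$ and $\one^{c(\bar k)}/(z_{\bar k}-\psi)$ at its two ends.
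\end{itemize}
Here $Q_e$ is the Novikov monomial of $[C_e]$. The rules involve only $\Gamma$. As in \cite{LLLZ}, we take them as the definition for arbitrary $\Gamma$, with independent variables $Q_e$.

The \emph{disk factor} of $k\in K_h$ is
\begin{equation}\label{eqn:disk}
D_k=\frac{(-1)^{n_3}z^{|c|-1}}{m_hd}\cdot\frac{\Gamma(\phi-n_3)}{n_1!\,\Gamma(\phi+n_2+1)}.
\end{equation}
The ratio of Gamma functions is a polynomial in $\phi$ of degree $n_1+|c|-1$.

\begin{definition}
Let $I=(k_1,\dots,k_n)$ be disk classes on arbitrary flags. The \emph{GW potential} $F_g[I]$ is the genus $g$ graph sum with $n$ labeled insertions $D_{k_j}\one^{c(k_j)}/(z_{k_j}-\psi)$, each placed on the triangle of its flag.
\end{definition}

This is a power series in $(Q,\tau)$ whose coefficients are rational functions of $\xi$ of degree zero. Up to orientation signs and symmetry factors, it is the localization definition of open invariants in \cite{FL, FLT}. For example, for a unimodular triangle with integer framing $f$ and $k=w\xi$,
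\[
D_k=\frac{(-1)^{(f+1)w}}{z_k}\cdot\frac{\prod_{j=1}^{w-1}(fw+j)}{w\cdot w!},
\]
which is $(-1)^w$ times the factor in \cite[Proposition 3.4]{FL}.

\subsection{The gluing equation}
The following factorization is known \cite{DF,Ro}. We prove it to fix the signs.

\begin{lemma}\label{lem:edge}
$\mathsf e_k=(m_hd)^2D_kD_{\bar k}$.
\end{lemma}

\begin{proof}
The line bundle tangent to $C_e$ has moving weights $z,\dots,n_1z$ and $-z,\dots,-n_1'z$. Consider the normal line with weight $a_2$ at one end and $a_3'$ at the other. By \eqref{eqn:weights}, its local sections at the two ends have weights $(\phi+n_2-j)z$ and $(\phi-n_3'+j)z$, for $j\ge0$. So the Euler class of its $H^0-H^1$ is $z^{n_2+n_3'+1}\Gamma(\phi+n_2+1)/\Gamma(\phi-n_3')$. The other normal line is obtained by exchanging the ends. Hence
\[
\mathsf e_k^{-1}=z^{n_1+n_2+n_3'+1}(-z)^{n_1'+n_2'+n_3+1}\,
\frac{n_1!\,\Gamma(\phi+n_2+1)}{\Gamma(\phi-n_3)}\cdot
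\frac{n_1'!\,\Gamma(\phi+n_2'+1)}{\Gamma(\phi-n_3')}.
\]
The first two factors equal $(-1)^{n_3+n_3'}z^{1-|c|}(-z)^{1-|c'|}$.
\end{proof}

From now on, a sum involving $g_1,g_2,I_1,I_2$ runs over all $g_1+g_2=g$ and $I_1\sqcup I_2=I$.

\begin{proposition}\label{pro:glue}
For every edge $e=\{h,\bar h\}$,
\begin{equation}\label{eqn:glue}
Q_e\frac{\partial F_g[I]}{\partial Q_e}=\sum_{k\in K_h}m_hd^2Q_e^d\Big(F_{g-1}[k,\bar k,I]+\sum F_{g_1}[k,I_1]\,F_{g_2}[\bar k,I_2]\Big).
\end{equation}
These equations determine the potentials with $I\ne\emptyset$ from their values at $Q=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:edge}, an edge labeled $\{k,\bar k\}$ amounts to two disk insertions and a factor $m_hd\,Q_e^d$. The operator $Q_e\partial/\partial Q_e$ marks one edge lying over $e$, with weight $d$. Cutting that edge gives \eqref{eqn:glue}. The last assertion follows by induction on the total degree in $Q$.
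\end{proof}

\section{The Mirror Theorem}\label{sec:mirror}

\subsection{The mirror of a chart}
Let $\bT^\vee=\mathrm{Hom}(N,\bC^*)$, with monomials $X^k$ for $k\in N$. Let $\varpi=d\log X^{e_1}\wedge d\log X^{e_2}$, where $e_1,e_2$ is an oriented basis of $N$. For a triangle $v$ put $Z_i=X^{b_i}$ and
\[
C_v^\circ=\{Z_1+Z_2+Z_3=0\}\subset\bT^\vee .
\]
Let $C_v$ be its smooth compactification. The function $\lambda=-Z_1/Z_3$ makes $C_v^\circ$ an unramified Galois cover of $\bP^1-\{0,1,\infty\}$. The Galois group $G_v^*$ acts by translations, and $c\in G_v$ is the character by which it acts on $X^{\sum c_ib_i}Z_3^{-|c|}$.

The flag $h$ has $m_h$ punctures. They lie over $\lambda=0$ and are distinguished by the value of $Y_h=X^{(b_2-b_3)/m_h}$, which is an $m_h$-th root of $-1$. On an edge $Y_{\bar h}=Y_h^{-1}$, and we \emph{match} the punctures of $h$ and $\bar h$ having the same value of $Y_h$. Gluing matched punctures gives a nodal curve $C_\Gamma$, marked at the punctures of the legs.

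For $b$ of age one, the form
\[
\Omega_b=|G_v|^{-1}X^{b-b_3}\,d\log(Z_2/Z_1)
\]
on $C_v$ is unchanged by cyclic relabeling. It has simple poles, with residues $-X^{b-b_3}/m_h$, at the punctures of the side $h$ containing $b$, if there is one. It has no other poles. Therefore the forms $\Omega_v=\sum_{b\in\triangle_v}\tau_b\Omega_b$ have opposite residues at matched punctures.

Every nontrivial character of $G_v^*$ occurs once in $H^1(C_v^\circ;\bC)$. The characters of age two are the inverses of those of the holomorphic forms $\Omega_b$. Hence
\begin{equation}\label{eqn:H1}
H^1(C_v^\circ;\bC)=H^1(C_v^\circ;\bC)^{G_v^*}\oplus\bigoplus_b\bC\,\Omega_b\oplus\cL_v,
\end{equation}
where $\cL_v=H^{0,1}(C_v)$ is the sum of the eigenspaces of age two.

\subsection{The mirror curve and its flat coordinates}
Let $P_v\subset C_v$ be the complement of small disks around the punctures. A holomorphic curve $P_v'\subset\bT^\vee$ close to $P_v$ has a \emph{flux} in $H^1(P_v;\bC)$. Its value on a loop is the integral of $\varpi$ over a thin cylinder from that loop to a nearby loop in $P_v'$. This is well defined because $\varpi$ vanishes on both curves.

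\begin{definition}\label{def:mirror}
Let all $Q_e\neq0$. A \emph{mirror curve} with parameters $(Q,\tau)$ is a compact Riemann surface $C$ made of pieces $P_v'$, an annulus (\emph{neck}) for each pair of matched punctures, and a disk with a marked point for each puncture of a leg. It carries holomorphic maps $X_v$ to $\bT^\vee$, defined on $P_v'$ and the adjacent necks and punctured disks, such that:
\begin{enumerate}
\item[(M1)] $X_v$ embeds $P_v'$ close to $P_v$ and is meromorphic at the marked points;
\item[(M2)] on the necks of $e=\{h,\bar h\}$, $X_v^k=Q_e^{\langle u_h,k\rangle}X_{v'}^k$ for all $k\in N$;
\item[(M3)] the flux of $P_v'$ lies in $\Omega_v+\cL_v$.
\end{enumerate}
\end{definition}

The definition involves no framing. The forms $d\log X^k$ are globally defined on $C$, but the functions $X^k$ are in general multivalued.

Call a meromorphic form \emph{normalized} if on every $P_v'$ it has no residues and its class lies in $\cL_v$.

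\begin{proposition}\label{pro:curve}
For $P_v$ large and $(Q,\tau)$ small, there is a unique mirror curve whose pieces are sufficiently close to the $P_v$. These curves form a holomorphic family. It extends over $Q_e=0$ as a family of nodal curves with central fiber $C_\Gamma$. Each smooth fiber has a unique normalized symmetric bidifferential $B$ whose only pole is a double pole on the diagonal with biresidue $1$.
\end{proposition}

\subsection{Topological recursion}
Put $x=-\log X^\xi$, and let $y$ be a linear combination of logarithms of monomials with $dy\wedge dx=\varpi$. For generic $\xi$ the zeros $r$ of $dx$ are simple, and $dy(r)\ne0$. Let $\sigma$ be the local involution at $r$ that preserves $x$. We write $\omega_g(I)=\omega_{g,n}(I)$ for a tuple $I$ of $n$ points. Set $\omega_{0,1}=y\,dx$, $\omega_{0,2}=B$, and otherwise \cite{EO}
\begin{multline*}
\omega_g(p,I)=\sum_r\Res_{w=r}\frac{\int_{\sigma w}^wB(p,\cdot)}{2\,(y(w)-y(\sigma w))\,dx(w)}\\
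\cdot\Big(\omega_{g-1}(w,\sigma w,I)+{\sum}'\omega_{g_1}(w,I_1)\,\omega_{g_2}(\sigma w,I_2)\Big),
\end{multline*}
where the prime omits the terms containing $\omega_{0,1}$. We use three standard facts \cite{EO,BEO}. They need $x$ and $y$ only near the points $r$.

\begin{enumerate}
\item[(T1)] For $2g-2+n>0$, the form $\omega_{g,n}$ is symmetric and normalized, with poles only at the points $r$. Moreover
$\omega_g(p,I)=\sum_r\Res_{w=r}\big(\int_r^wB(p,\cdot)\big)\,\omega_g(w,I)$.
\item[(T2)] For $p$ near $r$, the following are holomorphic functions of $x(p)$:
\begin{align*}
\mathsf L_g(p;I)&=dx^{-1}\big(\omega_g(p,I)+\omega_g(\sigma p,I)\big),\\
\mathsf Q_g(p;I)&=dx^{-2}\Big(\omega_{g-1}(p,\sigma p,I)+\sum\omega_{g_1}(p,I_1)\,\omega_{g_2}(\sigma p,I_2)\Big).
\end{align*}
\item[(T3)] Let $\mathsf R\theta=\sum_r\Res_r\Phi\theta$, where $d\Phi=y\,dx$ near $r$. If $2g-2+|I|>0$, then $\mathsf R\,\omega_g(\cdot,I)=(2-2g-|I|)\,\omega_g(I)$. For $I=\emptyset$ this defines the free energy $\omega_{g,0}$.
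\end{enumerate}

\subsection{Statement of the theorem}
Let $\alpha_h\ne0$. Near the ends of $P_v'$ belonging to $h$, define, with principal branches,
\[
T_k=X_v^k\,(-Z_2/Z_3)^{\phi_k},\qquad y_h=\frac{\log(-Z_2/Z_3)}{m_h\alpha_h}.
\]
The $T_k$ are the flat open coordinates. They satisfy $d\log T_k=-dx/z_k$. The function $y_h$ differs from $y$ by an affine function of $x$, and near $h$ we always take $\omega_{0,1}=y_h\,dx$.

Let $t$ be one of the $T_k$ with $d=1$, and let $\bar t$ be the corresponding $T_{\bar k}$. Then $T_k/t^d$ is constant on each end, and $dx=-\alpha_h\,d\log t$. Condition (M2) is equivalent to
\begin{equation}\label{eqn:neck}
t\,\bar t=Q_e,\qquad y_h=y_{\bar h}.
\end{equation}
Let $A_h$ be the union of the $m_h$ boundary loops of $P_v'$ belonging to $h$, each oriented so that $t$ has winding number one. For a form $\theta$ put
\[
\theta[k]=\frac1{2\pi i\,m_hd}\oint_{A_h}\frac{\theta}{T_k}.
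\]
This is the coefficient of $dT_k$ in the Laurent expansion of $\theta$. Applying it in each variable defines $\omega_g[k_1,\dots,k_n]$. Variables on the same flag run over disjoint parallel loops. Their order is irrelevant even for $B$, because $T_k^{-1}d(T_{k'}^{-1})$ is exact.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be any triangle complex.
\begin{enumerate}
\item[(a)] Let $g\ge0$ and $n\ge1$. Let $k_1,\dots,k_n$ be disk classes, and let $\xi$ be any framing with $\alpha_h\ne0$ on their flags. Then
\[
\omega_g[k_1,\dots,k_n]=(-1)^{g-1+n}F_g[k_1,\dots,k_n].
\]
\item[(b)] For $g\ge2$ and generic $\xi$, $\omega_{g,0}=(-1)^{g-1}F_g[\emptyset]$.
\end{enumerate}
In each case the left side is holomorphic near $(Q,\tau)=0$ and the right side is its Taylor series. If $\xi$ is not generic and $2g-2+n>0$, the left side of (a) is defined by holomorphic extension in $\xi$. The existence of this extension is part of the statement.
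\end{theorem}

The $Q$-derivatives of $F_0[\emptyset]$ and $F_1[\emptyset]$ are then given by \eqref{eqn:glue}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Until Section \ref{sec:framing}, $\xi$ is generic and $z_k+z_{k'}\ne0$ for all classes $k,k'$ on a common triangle. This excludes countably many directions.

\subsection{Construction of the mirror curve}\label{sec:construct}
We prove Proposition \ref{pro:curve}. On $C_v$ we have
\[
dx=-a_1\frac{d\lambda}{\lambda}+a_2\frac{d\lambda}{1-\lambda}.
\]
This form has $|G_v|$ simple zeros $r$, the points with $[Z_1:Z_2:Z_3]=[a_1:a_2:a_3]$. Take $P_v$ to contain them and to be bounded by the circles $|t|=\rho$. Choose small disks $U_r$ on which $x=x(r)+\zeta_r^2/2$, and let $P_v^\circ=P_v-\bigcup_rU_r$.

For small $\delta=(\delta_r)$, replace $U_r$ by the double cover of the disk $x(U_r)$ branched at $x(r)+\delta_r$. Then join matched punctures by the plumbing $t\bar t=Q_e$. This gives a family of nodal curves $C_{Q,\delta}$. Every member contains $P_v^\circ$ and carries the form $dx$. Let $\mathcal K$ be the relative dualizing sheaf twisted by the marked points.

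\smallskip\noindent\emph{Periods.}
Let $\mathcal V\subset\bigoplus_vH^1(P_v;\bC)/\cL_v$ consist of the classes with opposite periods around matched punctures. The period map
\begin{equation}\label{eqn:period}
H^0(C_{Q,\delta},\mathcal K)\longrightarrow\mathcal V
\end{equation}
is an isomorphism at the origin, by Hodge theory on the $C_v$. The spaces on the left form a vector bundle, so it is an isomorphism nearby. In particular,
\begin{equation}\label{eqn:vanish}
\text{a normalized section of $\mathcal K$ is zero.}
\end{equation}
It also follows that there is a unique normalized form $B(\cdot,p)$ with the required double pole at $p$, and that it depends holomorphically on the parameters. The cup product of two normalized classes is a sum of cup products on the $\cL_v$, so it vanishes. By the Riemann bilinear relations, $B$ is symmetric.

\smallskip\noindent\emph{A Cousin problem.}
In this subsection $y$ and $y_h$ denote the functions on the undeformed curves $C_v$. We look for a holomorphic form $\eta$ on $\bigsqcup P_v^\circ$ such that:
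\begin{enumerate}
\item $y\,dx+\eta$ extends holomorphically over the new disks;
\item $y_h\,dx+\eta$ extends to a section of $\mathcal K$ over each marked disk and each neck, with the same extension from both ends of a neck;
\item the class of $\eta$ on $P_v$ lies in $\Omega_v+\cL_v$.
\end{enumerate}
The obstruction to (1) and (2) lies in $H^1(\mathcal K)$. This space is zero if there are legs, and otherwise is one-dimensional and detected by the total residue. The forms $y\,dx$ and $y_h\,dx$ have zero periods on the gluing circles, so the obstruction vanishes. By cohomology and base change there is a solution of (1) and (2) holomorphic in the parameters. Its periods lie in $\mathcal V$, and so do those of $(\Omega_v)$. By \eqref{eqn:period}, there is a unique $\eta$ satisfying (1)--(3), and it is holomorphic in $(Q,\tau,\delta)$.

\smallskip\noindent\emph{Choice of $\delta$.}
On the new disk at $r$, write $x=x(r)+\delta_r+\zeta^2/2$ and $y\,dx+\eta=S_r(\zeta)\,d\zeta$. The function $y+\eta/dx$ is holomorphic there exactly when $S_r(0)=0$. At the origin of the parameter space $\eta=0$ and $S_r=y\zeta$.

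Differentiate there with respect to $\delta_r$, at fixed $x$. Since $\partial\zeta/\partial\delta_r=-1/\zeta$, we get $\dot\eta=\dot S_r\,d\zeta-dy$ on $U_r$, and $\dot\eta=\dot S_{r'}\,d\zeta$ on the other disks. So $\dot\eta$ is a normalized section of $\mathcal K$, and it vanishes. The Jacobian matrix of $(S_r(0))_r$ with respect to $\delta$ is therefore diagonal, with nonzero entries $(dy/d\zeta_r)(r)$. By the implicit function theorem, the equations $S_r(0)=0$ have a unique small solution $\delta(Q,\tau)$.

The pair $(x,\,y+\eta/dx)$ now defines maps $X_v$ satisfying (M1). Condition (2) gives \eqref{eqn:neck}. The flux is the class of $\eta$, so (3) gives (M3).

\smallskip\noindent\emph{Uniqueness.}
Let $C$ be any mirror curve with pieces close to the $P_v$. Over $P_v^\circ$ it is the graph of a function $y+\eta/dx$. Over $x(U_r)$ it is a double cover with one branch point near $x(r)$.

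On a neck, $Y_h$ is close to the same root of $-1$ on both boundary circles, hence everywhere by the maximum principle. So $t$ is a holomorphic function on the neck, and by the argument principle it is a coordinate. On a marked disk, $Y_h$ has winding number zero and hence no zero or pole, so the same reasoning applies. Thus $C=C_{Q,\delta}$ for a small $\delta$, the form $\eta$ satisfies (1)--(3), and $S_r(0)=0$. So $C$ is the curve constructed above. In particular, the construction does not depend on $\xi$. \qed

\smallskip
The numbers $\omega_g[I]$ are holomorphic in $(Q,\tau)$, including at $Q_e=0$. At $Q=0$ the curve is the union of the mirror curves of the single triangles, and $B$ is the sum of their kernels.

\subsection{One triangle at $\tau=0$}
Put $\partial\theta=d(\theta/dx)$, so that $(\partial\theta)[k]=-\theta[k]/z_k$. Let
\[
\beta_r=B(\cdot,r)/d\zeta_r,\qquad \Delta_r=-(dy/d\zeta_r)(r).
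\]
Let $V$ be the Frobenius algebra with orthonormal basis $e_r$ and idempotents $\Delta_re_r$. We quote two results. In both, $R$ acts on cohomological field theories by Givental's unit-preserving action, with $R^{-1}(\psi)$ applied to the insertions.

\begin{theorem}[\cite{Ey,DOSS}]\label{thm:DOSS}
Suppose that
\begin{equation}\label{eqn:hyp}
(\partial_1+\partial_2)B=-\sum_r\beta_r\otimes\beta_r,\qquad \partial(dy)=\sum_r\Delta_r\beta_r.
\end{equation}
Define $R$ by the formal Gaussian integrals at the points $r'$:
\[
R^{-1}(s)\,e_r=-\sqrt{\frac{s}{2\pi}}\sum_{r'}e_{r'}\int e^{-\zeta_{r'}^2/2s}\beta_r .
\]
Let $\Lambda_{g,n}$ be the action of $R$ on the topological field theory of $V$. For $2g-2+n>0$,
\[
\omega_{g,n}=\sum_{r_j,l_j}\int_{\Mbar_{g,n}}\Lambda_{g,n}(e_{r_1},\dots,e_{r_n})\prod_j\psi_j^{l_j}\cdot\prod_j(-\partial)^{l_j}\beta_{r_j}(p_j).
\]
\end{theorem}

\begin{theorem}[\cite{Ts}]\label{thm:Tseng}
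The equivariant GW theory of $\cX_v$ is the action on the topological field theory of $H_v$ of the operator given, in terms of Bernoulli polynomials, by
\[
R^{-1}(s)\,\one_c=\exp\Big(\sum_{i=1}^3\sum_{l\ge1}\frac{(-1)^{l+1}B_{l+1}(c_i)}{l(l+1)}\Big(\frac s{a_i}\Big)^l\Big)\,\one_c .
\]
\end{theorem}

Both identities \eqref{eqn:hyp} hold on $C_v$. In each, the two sides are normalized, are regular away from the points $r$, and have the same principal parts, so \eqref{eqn:vanish} applies.

Adding a multiple of $x$ to $y$ changes nothing here, so we may take
\[
dy=-\frac{d\log(Z_2/Z_1)}{a_3|G_v|}=\frac1{a_3|G_v|}\frac{d\lambda}{\lambda(1-\lambda)}.
\]
Then $\Delta_r^2=-1/(|G_v|^2a_1a_2a_3)$. For $c\in G_v$ put
\[
f_c=X^{\sum c_ib_i}(a_3/Z_3)^{|c|},\qquad \theta_c=(\partial+\kappa_c)(f_c\,dy),
\]
where $\kappa_c=0$ if $|c|\le1$ and $\kappa_c=(c_3-1)/a_3$ if $|c|=2$. For $b$ of age one, $f_b\,dy=-\Omega_b$.

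\begin{lemma}\label{lem:theta}
\begin{enumerate}
\item[(a)] The map $\one_c\mapsto\sum_rf_c(r)\Delta_re_r$ is an algebra isomorphism $H_v\to V$ that changes the sign of the pairing.
\item[(b)] $\theta_c=\sum_rf_c(r)\Delta_r\beta_r$.
\item[(c)] The isomorphism in (a) identifies the two operators $R$.
\item[(d)] $\theta_c[k]=\delta_{c,c(k)}D_k/z_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At $r$ we have $a_3Z_i/Z_3=a_i$, so the values $f_c(r)$ multiply as the $\one_c$ do. The points $r$ form a free $G_v^*$-orbit. Hence the map is bijective, and $\sum_rf_c(r)\Delta_r^2=-(\one_c,\one)$.

(b) The two sides have the same principal parts at the points $r$. If $|c|\le1$, then $f_c\,dy/dx$ is regular at the punctures, so $\theta_c$ is exact and regular there.

Suppose $|c|=2$. Then all $c_i>0$, and $f_c\,dy$ is regular at the punctures except where $\mu=Z_3/Z_1$ vanishes. There $f_c\,dy/dx$ is $\mu^{c_3-1}$ times a power series in $\mu$. Since $dx=-a_3(1+O(\mu))\,d\mu/\mu$, the operator $d/dx+\kappa_c$ kills the leading term. So $\theta_c$ is regular. It lies in an eigenspace of age two, so it is normalized. In all cases \eqref{eqn:vanish} applies.

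(c) By (b) and $G_v^*$-equivariance, the operator $R^{-1}$ of Theorem \ref{thm:DOSS} multiplies the image of $\one_c$ by a scalar series. This series is the asymptotic expansion of $\int e^{-x/s}\theta_c$ at a point $r$, normalized to start with $1$. Its coefficients are rational in the $a_i$, so we may assume $a_1,a_2,s>0$ and integrate over $0<\lambda<1$. Up to a factor $Ce^{C'/s}$, the integral is
\[
\Big(\frac1s+\kappa_c\Big)\frac{\Gamma(c_1+a_1/s)\,\Gamma(c_2+a_2/s)}{\Gamma(|c|-c_3-a_3/s)}
=\mathrm{const}\cdot s^{|c|-2}\,\frac{\Gamma(c_1+a_1/s)\,\Gamma(c_2+a_2/s)}{\Gamma(1-c_3-a_3/s)}.
\]
Stirling's series and $B_l(1-c_3)=(-1)^lB_l(c_3)$ give the series of Theorem \ref{thm:Tseng}.

(d) By (b), $\theta_c$ does not depend on the cyclic labeling, so we may take $h=[b_2,b_3]$. The function $T_k$ transforms by the character $c(k)$, so $\theta_c[k]=0$ unless $c=c(k)$. In that case
\[
f_c/T_k=(-1)^{n_1+n_2}a_3^{|c|}\,\lambda^{-n_1}(1-\lambda)^{-n_2-\phi}.
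\]
The cycle $A_h$ covers a loop around $\lambda=0$ with degree $|G_v|$. Therefore
\[
\theta_c[k]=\Big(\kappa_c-\frac1z\Big)\frac{(-1)^{|c|+n_3}a_3^{|c|-1}}{m_hd}\cdot\frac{\Gamma(\phi-n_3+1-|c|)}{n_1!\,\Gamma(\phi+n_2+1)}.
\]
By \eqref{eqn:weights}, $\phi-n_3=c_3-a_3/z$. In each of the cases $|c|=0,1,2$, the expression reduces to $D_k/z$.
\end{proof}

Changing the sign of the pairing multiplies $\Lambda_{g,n}$ by $(-1)^{g-1}$ and each dual basis vector by $-1$. So for $2g-2+n>0$,
\begin{equation}\label{eqn:vertex}
\omega_{g,n}=(-1)^{g-1+n}\sum_{c^j,l_j}\big\langle\one^{c^1}\psi^{l_1},\dots,\one^{c^n}\psi^{l_n}\big\rangle_g\prod_j(-\partial)^{l_j}\theta_{c^j}(p_j).
\end{equation}
Since $\sum_l\psi^l\big((-\partial)^l\theta_c\big)[k]=\delta_{c,c(k)}D_k/(z_k-\psi)$, this gives Theorem \ref{thm:main}(a) for one triangle at $\tau=0$ in the stable range.

For the disk, $\partial^2\omega_{0,1}=\theta_0$ gives $\omega_0[k]=\delta_{c(k),0}\,z_kD_k$. For the annulus, \eqref{eqn:hyp} gives
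\[
\omega_0[k,k']=-\frac{D_kD_{k'}\,(\one^{c(k)},\one^{c(k')})}{z_k+z_{k'}}.
\]
These are the unstable terms of Section \ref{sec:GW}, with the required signs.

Finally, $\mathsf R\,(-\partial)^l\theta_c=\delta_{l,1}(\one_c,\one)$. For $l=0$ this holds because $d\Phi(r)=0$. For $l\geq1$, integration by parts gives $\sum_r\Res_r(d^{l-1}y/dx^{l-1})\,\theta_c$. This equals $-\sum_rf_c(r)\Delta_r^2$ for $l=1$, and vanishes by the residue theorem for $l\ge2$. With \eqref{eqn:vertex} and the dilaton equation $\langle\one\psi\rangle_g=(2g-2)\langle\ \rangle_g$, we obtain Theorem \ref{thm:main}(b) for one triangle at $\tau=0$.

\subsection{A variational lemma}
Let $\nabla$ be $\partial/\partial\tau_b$ or $Q_e\,\partial/\partial Q_e$, taken at fixed $x$ in each chart. Let $\gamma$ be a fixed chain that avoids the disks $U_r$; in the second case it lies in the necks of $e$. In the two cases define
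\begin{align}
\sE_g(I)&=\nabla\omega_g(I)-\int_{w\in\gamma}\omega_g(w,I),\label{eqn:E1}\\
\sE_g(I)&=\nabla\omega_g(I)-\frac1{4\pi i}\int_{w\in\gamma}\frac{\omega_{g-1}(w,w,I)+\sum\omega_{g_1}(w,I_1)\,\omega_{g_2}(w,I_2)}{d\log t(w)}.\label{eqn:E2}
\end{align}

\begin{lemma}\label{lem:var}
Suppose that each $p\mapsto\sE_g(p,I)$ extends to a normalized meromorphic section of $\mathcal K$ with poles only at the points $r$. Then $\sE_g(I)=0$ whenever $I\ne\emptyset$ or $g\ge2$.
\end{lemma}

\begin{proof}
We show by induction on $2g+|I|$ that $\sE_g(p,I)=0$. By \eqref{eqn:vanish}, it suffices to show that this form is holomorphic at each $r$. If $g=0$ and $I=\emptyset$, the integral term is holomorphic at $r$. So is $(\nabla y)\,dx$, because $\nabla y$ has at most a simple pole.

For a family $\Psi_g(p;I)$, define in the two cases
\begin{align*}
\cD\Psi_g(p;I)&=\nabla\Psi_g(p;I)-\int_\gamma\Psi_g(p;w,I),\\
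\cD\Psi_g(p;I)&=\nabla\Psi_g(p;I)-\frac1{4\pi i}\int_\gamma\frac{\Psi_{g-1}(p;w,w,I)+2\sum\Psi_{g_1}(p;w,I_1)\,\omega_{g_2}(w,I_2)}{d\log t(w)}.
\end{align*}
The operator $\cD$ preserves holomorphy in $x(p)$. So $\cD\mathsf L$ and $\cD\mathsf Q$ are holomorphic, by (T2). Expanding the products gives
\begin{align*}
dx\cdot\cD\mathsf L_g(p;I)&=\sE_g(p,I)+\sE_g(\sigma p,I),\\
dx^2\cdot\cD\mathsf Q_g(p;I)&=\sE_{g-1}(p,\sigma p,I)\\
&\quad+\sum\big(\sE_{g_1}(p,I_1)\,\omega_{g_2}(\sigma p,I_2)+\omega_{g_1}(p,I_1)\,\sE_{g_2}(\sigma p,I_2)\big).
\end{align*}
In the second case, the terms of $\sE_{g-1}(p,\sigma p,I)$ that separate $p$ from $\sigma p$ come from the products in $\mathsf Q_{g-1}(p;w,w,I)$.

Put $\varepsilon(p)=\sE_g(p,I)/dx$. By induction, the two identities say that
\[
\varepsilon(p)+\varepsilon(\sigma p)\qquad\text{and}\qquad y(\sigma p)\,\varepsilon(p)+y(p)\,\varepsilon(\sigma p)
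\]
are holomorphic. Hence so is $(y(p)-y(\sigma p))\,\varepsilon(p)$. The first factor has a simple zero, so $\varepsilon\,dx$ is holomorphic at $r$. This completes the induction.

Now let $g\ge2$ and $I=\emptyset$. Then
\[
(2-2g)\nabla\omega_{g,0}=\sum_r\Res_r(\nabla\Phi)\,\omega_{g,1}+\mathsf R\,\nabla\omega_{g,1}.
\]
Substitute the formulas just proved for $\nabla\omega_{0,1}$ and $\nabla\omega_{g,1}$, and use (T1), (T3) and $\mathsf RB(\cdot,w)=0$. In the first case the right side is $(1+(1-2g))\int_\gamma\omega_{g,1}$. In the second case it is
\[
\frac1{4\pi i}\int_\gamma\frac{(2-2g)\,\omega_{g-1}(w,w)+2\sum(1-2g_1)\,\omega_{g_1}(w)\,\omega_{g_2}(w)}{d\log t},
\]
where the term $g_1=0$ comes from $\nabla\Phi$. Symmetrizing in $g_1,g_2$ replaces $2(1-2g_1)$ by $2-2g$. In both cases $\sE_g(\emptyset)=0$.
\end{proof}

\subsection{Twisted sectors}
Let $\Gamma$ still be one triangle. By Section \ref{sec:construct}, the complement of the disks $U_r$ is independent of $\tau$. Let $\gamma$ be a complex linear combination of loops and of paths between punctures in this complement. Then $\int_\gamma B(\cdot,p)$ is a section of $\mathcal K$. By the bilinear relations, its period over a cycle annihilated by $\cL_v$ is $2\pi i$ times the intersection number with $\gamma$, up to a fixed sign. The intersection pairing is perfect. So there is a chain $\gamma_b$, independent of $\tau$, for which this form has class $\Omega_b$ modulo $\cL_v$.

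Take $\gamma=\gamma_b$ in \eqref{eqn:E1}. The hypothesis of Lemma \ref{lem:var} holds for $\omega_{0,1}$ by (M3). It holds for the other forms by (T1), since $\nabla B$ is regular on the diagonal. Iterating the lemma gives
\[
\frac{\partial^l\omega_{g,n}}{\partial\tau_{b^1}\cdots\partial\tau_{b^l}}\Big|_{\tau=0}=\int_{\gamma_{b^1}}\!\cdots\int_{\gamma_{b^l}}\omega_{g,n+l}\Big|_{\tau=0}.
\]

At $\tau=0$ we have $\int_{\gamma_b}B=\Omega_b=-f_b\,dy$. By Lemma \ref{lem:theta},
\[
\int_{\gamma_b}\theta_c=\sum_rf_c(r)f_b(r)\Delta_r^2=-(\one_c,\one_b).
\]
For $j\ge1$, the form $\partial^j\theta_c$ is the differential of a function vanishing at the punctures, so its integral over $\gamma_b$ is zero. Thus each integration in \eqref{eqn:vertex} inserts $\one_b$ and cancels one sign.

The only unstable term is $(g,n,l)=(0,1,1)$. There $\partial\Omega_b=-\theta_b$ gives $\Omega_b[k]=\delta_{b,c(k)}D_k$, as required. This proves the theorem for one triangle and all $\tau$, and hence for every $\Gamma$ at $Q=0$.

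\subsection{Gluing}
Fix an edge $e=\{h,\bar h\}$, and let all edge parameters be nonzero. In \eqref{eqn:E2} let $\gamma$ consist of the circles $|t|=\rho/2$ in the necks of $e$, oriented like $A_h$. The derivative $\nabla$ is taken at fixed $t$ outside $\gamma$ and at fixed $\bar t$ inside. It is unambiguous on all other necks.

We check the hypothesis of Lemma \ref{lem:var}. Let $\theta=\omega_g(\cdot,I)$. Since $t\bar t=Q_e$, the outer value of $\nabla\theta$ minus the inner value is $-d(\theta/d\log t)$. The only part of the integral in $\sE_g(p,I)$ that jumps as $p$ crosses $\gamma$ is
\[
\frac1{2\pi i}\int_{w\in\gamma}\frac{B(w,p)\,\theta(w)}{d\log t(w)}.
\]
By Cauchy's formula, its outer value minus its inner value is also $-d(\theta/d\log t)$. So $\sE_g(p,I)$ extends across $\gamma$.

The form $\nabla\theta$ is normalized: for $\omega_{0,1}$ by (M3), and otherwise because $\theta$ is. The integral term is normalized because $\gamma$ avoids the pieces $P_v'$. The condition on poles follows from (T1) and the regularity of $\nabla B$ on the diagonal. Hence $\sE_g(I)=0$ whenever $I\ne\emptyset$ or $g\ge2$.

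A holomorphic form on the necks of $e$ has a Laurent expansion
\[
\theta=\theta^0\,d\log t+\sum_{k\in K_h}\big(\theta[k]\,dT_k+\theta[\bar k]\,dT_{\bar k}\big),
\]
with $\theta^0$ locally constant. Normalized forms have $\theta^0=0$. Since $T_kT_{\bar k}=Q_e^d$, orthogonality of characters gives
\begin{equation}\label{eqn:parseval}
\frac1{2\pi i}\int_\gamma\frac{\theta\,\theta'}{d\log t}=-\sum_{k\in K_h}m_hd^2Q_e^d\big(\theta[k]\,\theta'[\bar k]+\theta[\bar k]\,\theta'[k]\big),
\end{equation}
provided one of the two forms has no $d\log t$ term. This holds for every term of \eqref{eqn:E2} in our range, since $\omega_{0,1}$ is never multiplied by itself.

Now take the coefficient $[k_1,\dots,k_n]$ of the identity $\sE_g=0$. This operation commutes with $\nabla$, because each $T_k$ is locally a fixed function of $x$. We obtain
\[
Q_e\frac{\partial\omega_g[I]}{\partial Q_e}=-\sum_{k\in K_h}m_hd^2Q_e^d\Big(\omega_{g-1}[k,\bar k,I]+\sum\omega_{g_1}[k,I_1]\,\omega_{g_2}[\bar k,I_2]\Big).
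\]
So the series $(-1)^{g-1+|I|}\omega_g[I]$ satisfy \eqref{eqn:glue}. They agree with $F_g[I]$ at $Q=0$. Proposition \ref{pro:glue} gives (a), and the case $I=\emptyset$ then gives (b).

\subsection{Arbitrary framing}\label{sec:framing}
The curve $C$ and the kernel $B$ do not depend on $\xi$. Near a generic framing, all the $\omega_{g,n}$ depend holomorphically on $\xi$. The numbers $\omega_0[k]$ and $\omega_0[k,k']$ do so wherever $\alpha_h\neq0$ on the flags involved. In these cases the theorem follows by continuity.

It remains to treat $2g-2+n>0$ at a non-generic framing $\xi_0$. We use the $x$-$y$ swap formula \cite[Theorem 2.8, Remarks 2.13 and 2.14]{ABDKS}, in the following form. Suppose that $dx$ and $dy$ have simple disjoint zeros and the same poles. Let $\omega^\vee$ be given by the recursion with $x$ and $y$ exchanged. Then $\omega_{g,n}/\prod dx_j$ is a universal polynomial in the functions $dy_j/dx_j$, the $y$-derivatives of the $x_j$, and the $y$-derivatives of the functions $\omega^\vee_{g',n'}/\prod dy$ with $(g',n')\ne(0,1)$. On a diagonal, $dy\,dy'/(y-y')^2$ is first subtracted from $B$.

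That result is stated for $B$ normalized on $A$-cycles. Both sides depend rationally on the normalizing Lagrangian subspace of $H^1(C;\bC)$, and rational Lagrangian subspaces are Zariski dense. So it holds for our $B$.

Let $x_0$ belong to $\xi_0$. Choose $y$ in a generic direction and put $x_\epsilon=x_0+\epsilon y$. For small $\epsilon\ne0$ the corresponding framing is generic, and the swap formula applies for small $(Q,\tau)$. The forms $\omega^\vee_{g',n'}$ that occur do not depend on $\epsilon$, and they are holomorphic in $(Q,\tau)$ near $0$. On the flags of the $k_j$ we have $\alpha_h(\xi_0)\ne0$, so $dx_0$ and $dy$ do not vanish on or inside the loops $A_h$.

The swap formula therefore extends $\omega_g[I]$ holomorphically to a neighborhood of $(\epsilon,Q,\tau)=0$. Its Taylor coefficients in $(Q,\tau)$ agree with those of $(-1)^{g-1+n}F_g[I]$ for $\epsilon\ne0$. So the latter are regular at $\xi_0$, and the identity holds there. This completes the proof of Theorem \ref{thm:main}. \qed

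\section{Explicit Mirror Formulae}\label{sec:formula}

\subsection{Smooth targets}
Suppose that all triangles are unimodular. Then $\cL_v=0$ and there are no parameters $\tau$.

\subsubsection*{$B$-model:}
The curve $C_\Gamma$ is a maximally degenerate stable curve, of some type $(\fg,\fn)$. By \eqref{eqn:neck}, the $Q_e$ are coordinates on its universal deformation space. The form $d\log X^k$ is the logarithmic form with period $2\pi i\langle u_h,k\rangle$ on each $A_h$. The kernel $B$ is normalized on the vanishing cycles. Condition (M3) reads
\begin{equation}\label{eqn:mean}
\oint_{A_h}\log(-Z_2/Z_3)\,d\log(Z_1/Z_3)=0\qquad\text{for all flags }h.
\end{equation}

\subsubsection*{Mirror formula:}
For a brane on $h$, Theorem \ref{thm:main} gives
\begin{equation}\label{eqn:AJ}
d\Big(\sum_kF_0[k]\,T_k\Big)=-\log(-Z_2/Z_3)\,d\log t .
\end{equation}
The sum is over $K_h$ for an outer brane and over $K_h\sqcup K_{\bar h}$ for an inner brane. By \eqref{eqn:glue} and \eqref{eqn:parseval},
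\begin{equation}\label{eqn:F0}
Q_e\frac{\partial F_0[\emptyset]}{\partial Q_e}=-\frac1{4\pi i}\oint_{A_h}\log^2(-Z_2/Z_3)\,d\log(Z_1/Z_3).
\end{equation}

\subsection{Semi-projective targets}
Let $\Gamma$ be a regular triangulation of a convex polygon, and let $H=\sum_bq_bX^b$, summed over its lattice points. Near the large radius limit, the curve $H=0$ decomposes into necks, marked disks, and pieces which after translation are close to the $P_v$ \cite[Section 5]{FLZ2}.

A further small translation of a chart adds an arbitrary small $G_v^*$-invariant class to its flux. By \eqref{eqn:H1}, there are a unique such translation and a unique $\tau_v$ for which (M3) holds. The residues of $\Omega_v$ on a flag sum to zero, so the mean of $y_h$ over $A_h$ is then zero. Hence $y_h=y_{\bar h}$ on each neck. It follows that adjacent charts are related as in (M2) for some $Q_e$. Comparing periods shows that $\tau_v$ and $\tau_{v'}$ agree on the common side.

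So the Hori-Vafa curve is a mirror curve in the sense of Definition \ref{def:mirror}, with $(Q,\tau)$ given by its periods. It is the case in which the translations in (M2) compose to the identity around every cycle of $\Gamma$. Theorem \ref{thm:main} becomes the remodeling theorem, with the mirror map expressed by periods.

In the smooth case the mirror map is explicit. Let $A_b(q)$ be the constant term of $\log(H/q_bX^b)$, expanded where the term $b$ dominates. Then
\[
A_b(q)=\sum_\beta\frac{(-1)^{-\beta_b-1}(-\beta_b-1)!}{\prod_{b'\ne b}\beta_{b'}!}\,q^\beta,
\]
summed over the integral affine relations $\beta$ among the lattice points whose only negative entry is $\beta_b$. These are the series $A_i$ of \cite[Section 4.3]{FL}.

Put $U=q_{b_1}X^{b_1}/q_{b_3}X^{b_3}$ and $W=q_{b_2}X^{b_2}/q_{b_3}X^{b_3}$. For $|U|$ small and fixed, $H$ has exactly one zero $W(U)$ with $\frac12<|W|<2$. Thus $H/q_{b_3}X^{b_3}$ is $1-W/W(U)$ times a unit with a single-valued logarithm. Averaging the logarithm over $|W|=\frac12$ and over $|W|=2$ shows that the mean of $\log(-W(U))$ is $A_{b_3}-A_{b_2}$. So \eqref{eqn:mean} holds in the charts in which $Z_i$ is proportional to $q_{b_i}e^{A_{b_i}}X^{b_i}$. With $D_b$ the toric divisors, this gives
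\[
Q_e=\prod_b\big(q_be^{A_b}\big)^{D_b\cdot C_e},\qquad
-T_\xi=-UW^f\,e^{A_{b_1}+fA_{b_2}-(f+1)A_{b_3}},
\]
where $\xi=(b_1-b_3)+f(b_2-b_3)$. These are the closed and open mirror maps of \cite{FL}, and \eqref{eqn:AJ} is the Abel-Jacobi form of their theorem.

\subsection{A non-projective toric orbifold}
Let $p_1,p_2,p_3$ be $(0,0),(4,0),(0,4)$, and let $s_1,s_2,s_3$ be $(1,1),(2,1),(1,2)$. Triangulate the triangle $p_1p_2p_3$ by the segments $s_is_{i+1}$, $p_is_i$ and $p_is_{i+1}$, with indices modulo $3$.

The class of the curve dual to $p_is_{i+1}$ is a positive multiple of the relation $[p_{i+1}]-[p_i]+4[s_i]-4[s_{i+1}]$. These three relations sum to zero. So the corresponding monomials in the $q_b$ have product $1$ and cannot all be small, and the Hori-Vafa family has no large radius limit for this fan. Theorem \ref{thm:main} applies nevertheless, with a mirror curve on which the $X^k$ are multivalued.

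\subsection{The banana configuration}
Cut the unit square along a diagonal and identify its opposite sides. The resulting complex has two triangles, three edges and no legs. It describes three $(-1,-1)$-curves meeting in two points \cite{HIV,Br}.

\subsubsection*{$B$-model:}
Let
\[
\Theta=\sum_{(i,j)\in\bZ^2}Q_1^{\binom i2}Q_2^{\binom j2}Q_3^{\binom{i+j}2}X^iY^j .
\]
For small $Q$, the computation of the mirror map above applies to $\Theta$. By quasi-periodicity all the $A_b$ are equal, so there is no mirror correction. The mirror curve is the genus two curve $\Theta=0$ in the quotient of $(\bC^*)^2$ by the translations $(Q_1Q_3,Q_3)$ and $(Q_3,Q_2Q_3)$. The forms $dx$ and $dy$ are holomorphic.

\subsubsection*{Mirror formula:}
By Theorem \ref{thm:main}, topological recursion on this curve computes the open GW potentials of the banana configuration in all genera, and its closed potentials for $g\ge2$.

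As a check in genus zero, put $p=Q_2Q_3$ and $\vartheta(Y)=\sum_jp^{\binom j2}Y^j$. On the neck of the first edge, to first order in $X$ and $Q_1/X$,
\[
\log(-Y)=\frac{X\,\vartheta(-Q_3)+(Q_1/X)\,Q_3\,\vartheta(-Q_3^{-1})}{\prod_{n\ge1}(1-p^n)^3}.
\]
Then \eqref{eqn:F0} and the Jacobi triple product give
\begin{align*}
\frac{\partial F_0[\emptyset]}{\partial Q_1}\Big|_{Q_1=0}
&=(1-Q_3)^2\prod_{n\ge1}\frac{(1-p^nQ_3)^2(1-p^nQ_3^{-1})^2}{(1-p^n)^4}\\
&=1-2Q_2-2Q_3+Q_2^2+8Q_2Q_3+Q_3^2+\cdots.
\end{align*}
These coefficients agree with the genus zero invariants of one banana configuration found in \cite{Br}.

\begin{thebibliography}{ADKMV}

\bibitem[ADKMV]{ADKMV} M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mari\~no, C. Vafa, \emph{Topological strings and integrable hierarchies}, Comm. Math. Phys. 261 (2006).

\bibitem[AKMV]{AKMV} M. Aganagic, A. Klemm, M. Mari\~no, C. Vafa, \emph{The topological vertex}, Comm. Math. Phys. 254 (2005).

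\bibitem[AKV]{AKV} M. Aganagic, A. Klemm, C. Vafa, \emph{Disk instantons, mirror symmetry and the duality web}, Z. Naturforsch. A 57 (2002).

\bibitem[AV]{AV} M. Aganagic, C. Vafa, \emph{Mirror symmetry, D-branes and counting holomorphic discs}, arXiv:hep-th/0012041.

\bibitem[ABDKS]{ABDKS} A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, \emph{Log topological recursion through the prism of $x-y$ swap}, Int. Math. Res. Not. (2024), arXiv:2312.16950.

\bibitem[BEO]{BEO} G. Borot, B. Eynard, N. Orantin, \emph{Abstract loop equations, topological recursion and new applications}, Commun. Number Theory Phys. 9 (2015).

\bibitem[BKMP]{BKMP} V. Bouchard, A. Klemm, M. Mari\~no, S. Pasquetti, \emph{Remodeling the B-model}, Comm. Math. Phys. 287 (2009).

\bibitem[BS]{BS} V. Bouchard, P. Su{\l}kowski, \emph{Topological recursion and mirror curves}, arXiv:1105.2052.

\bibitem[Br]{Br} J. Bryan, \emph{The Donaldson-Thomas partition function of the banana manifold}, with an appendix with S. Pietromonaco, arXiv:1902.08695.

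\bibitem[CCFZ]{CCFZ} J. Chen, L. Chen, B. Fang, Z. Zong, \emph{Conifold factorization in topological recursion and Gromov-Witten theory}, arXiv:2610.01557.

\bibitem[DF]{DF} D.-E. Diaconescu, B. Florea, \emph{Localization and gluing of topological amplitudes}, Comm. Math. Phys. 257 (2005).

\bibitem[DOSS]{DOSS} P. Dunin-Barkowski, N. Orantin, S. Shadrin, L. Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem[Ey]{Ey} B. Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. 8 (2014).

\bibitem[EO1]{EO} B. Eynard, N. Orantin, \emph{Invariants of algebraic curves and topological expansion}, Commun. Number Theory Phys. 1 (2007).

\bibitem[EO2]{EO2} B. Eynard, N. Orantin, \emph{Computation of open Gromov-Witten invariants for toric Calabi-Yau 3-folds by topological recursion, a proof of the BKMP conjecture}, Comm. Math. Phys. 337 (2015).

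\bibitem[FL]{FL} B. Fang, C.-C. M. Liu, \emph{Open Gromov-Witten invariants of toric Calabi-Yau 3-folds}, Comm. Math. Phys. 323 (2013), arXiv:1103.0693.

\bibitem[FLT]{FLT} B. Fang, C.-C. M. Liu, H.-H. Tseng, \emph{Open-closed Gromov-Witten invariants of 3-dimensional Calabi-Yau smooth toric DM stacks}, Forum Math. Sigma 10 (2022).

\bibitem[FLYZ1]{FLYZ1} B. Fang, C.-C. M. Liu, S. Yu, Z. Zong, \emph{Remodeling conjecture with descendants}, arXiv:2504.15696.

\bibitem[FLYZ2]{FLYZ2} B. Fang, C.-C. M. Liu, S. Yu, Z. Zong, \emph{All-genus open mirror symmetry for toric Calabi-Yau 3-orbifolds with multiple branes}, arXiv:2609.12955.

\bibitem[FLZ1]{FLZ1} B. Fang, C.-C. M. Liu, Z. Zong, \emph{All genus open-closed mirror symmetry for affine toric Calabi-Yau 3-orbifolds}, Algebr. Geom. 7 (2020).

\bibitem[FLZ2]{FLZ2} B. Fang, C.-C. M. Liu, Z. Zong, \emph{On the remodeling conjecture for toric Calabi-Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020).

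\bibitem[GXZ]{GXZ} S. Guo, J. Xu, Q. Zhang, \emph{Structure of higher-genus open-closed Gromov-Witten theory of $\cO_{\bP^1}(p-1)\oplus\cO_{\bP^1}(-p-1)$}, arXiv:2609.40257.

\bibitem[HIV]{HIV} T. Hollowood, A. Iqbal, C. Vafa, \emph{Matrix models, geometric engineering and elliptic genera}, J. High Energy Phys. (2008).

\bibitem[KL]{KL} A. Kanazawa, S.-C. Lau, \emph{Local Calabi-Yau manifolds of type $\tilde A$ via SYZ mirror symmetry}, J. Geom. Phys. 139 (2019).

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Airy structures and symplectic geometry of topological recursion}, arXiv:1701.09137.

\bibitem[LLLZ]{LLLZ} J. Li, C.-C. M. Liu, K. Liu, J. Zhou, \emph{A mathematical theory of the topological vertex}, Geom. Topol. 13 (2009).

\bibitem[Liu]{Liu} C.-C. M. Liu, \emph{Localization in Gromov-Witten theory and orbifold Gromov-Witten theory}, Handbook of Moduli, Vol. II (2013), arXiv:1107.4712.

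\bibitem[Ro]{Ro} D. Ross, \emph{Localization and gluing of orbifold amplitudes: the Gromov-Witten orbifold vertex}, Trans. Amer. Math. Soc. 366 (2014).

\bibitem[Ts]{Ts} H.-H. Tseng, \emph{Orbifold quantum Riemann-Roch, Lefschetz and Serre}, Geom. Topol. 14 (2010).

\end{thebibliography}

\end{document}
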